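\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\sC}{\mathsf C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\oM}{\overline{\mathcal M}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title[Field theories and stable maps]{Classifying field theories on the space of stable maps}
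\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the semisimple field theories on the stacks of twisted stable maps into an arbitrary smooth proper Deligne--Mumford stack with projective coarse moduli space, in cohomology and in the Chow ring. Each is obtained by Givental's graph sum from kappa classes and from classes that depend only on the image cycle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work over $\mathbb C$, with coefficients in an algebraically closed field $\Lambda$ of characteristic $0$. The symbol $A^k(T)$ stands for either $\CH^k(T)\otimes\Lambda$ or $H^{2k}(T,\Lambda)$; everything below applies to both.

\subsection{The problem of classes that glue}
Let $\cX$ be a connected, smooth, proper Deligne--Mumford stack with projective coarse moduli space $X$. Let $\cK_{g,n}(\cX)$ be the stack of balanced twisted stable maps into $\cX$. Abramovich and Vistoli proved that it is proper in each degree \cite[Theorem 1.4.1]{AV}.

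The cohomology of $\cK_{g,n}(\cX)$ is out of reach in general. However, the classes needed in enumerative geometry come in systems compatible with the gluing of curves. The multiplicative characteristic classes of $R\pi_*f^*E$, for a vector bundle $E$ on $\cX$, are the standard example \cite{CG,Ts}. One expects others to come from counting lifts of a curve to a fibration over $\cX$. We ask for a description of all such systems, under a nondegeneracy hypothesis.

\subsection{When the target is a point}
For $\cX$ a point these systems are cohomological field theories. Teleman \cite{Te} proved that the semisimple ones are given by Givental's formula \cite{Gi}. His proof rests on Harer stability and the Madsen--Weiss theorem \cite{MW}.

Cohen and Madsen \cite{CM} extended those topological results to \emph{continuous} maps from surfaces to a simply connected space. Algebraic maps behave differently. For example, a very general quintic threefold contains two lines whose difference has infinite order modulo algebraic equivalence \cite{Gr}. A character of the group of $1$-cycles modulo algebraic equivalence which separates them gives a system of locally constant functions, compatible with gluing, that does not come from topology. So a classification must allow for functions of the image cycle. We show that in positive degree nothing else has to be added to Givental's formula, whatever the geometry of curves in $\cX$.

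\subsection{Field theories over a stack}
By a \emph{class} on $\cK_{g,n}(\cX)$ we mean a choice of an element of $A^*(T)$ for each family over a smooth projective variety $T$, compatible with pullback. Ordinary cohomology classes and operational Chow classes give examples. A class can be capped with any algebraic cycle class, such as the virtual class, by passing to smooth alterations of subvarieties.

\begin{definition}
Let $V$ be a finite-dimensional $\Lambda$-vector space with a nondegenerate symmetric form $\eta$. A \emph{field theory over $\cX$} is a system of classes
$\Omega(v_1,\dots,v_n)$ on $\cK_{g,n}(\cX)$, for $g\ge0$ and $n\ge1$, multilinear in $v_l\in V$ and equivariant under permutations, with the following property. If a family is obtained by gluing two markings of one or two other families, then its class is obtained from the product of their classes by inserting $\eta^{-1}\in V\otimes V$ at these markings.

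The theory is \emph{semisimple} if $V$ has an orthogonal basis $e_i$ such that the degree zero part $\Omega^0$ vanishes when two different $e_i$ are inserted, while the locally constant functions $u_i=\Omega^0(e_i,\dots,e_i)$ vanish nowhere.
\end{definition}

This condition has nothing to do with the quantum cohomology of $\cX$, about which we assume nothing. We call the indices $i$ \emph{colors}. We scale $e_i$ so that $u_i=\theta_i:=\eta(e_i,e_i)$ on constant maps of genus $0$ with three markings.

The classification has three ingredients.

(1) For $b\in A^*(\cX)$ and $j\ge-1$ put
$\kappa_j(b)=\pi_*\bigl(c_1(\omega_{\log})^{j+1}f^*b\bigr)$, where $\pi$ is the universal curve, $f$ the universal map, and $\omega_{\log}$ the dualizing sheaf twisted by the markings.

(2) A family $\cC\to T$ pushes forward to a cycle $[\cC]$ on $T\times X$. A \emph{cycle character} is a system of classes $\chi$ on the $\cK_{g,n}(\cX)$ such that $\sum m_a\chi(\cC_a)=0$ whenever $\sum m_a[\cC_a]=0$ as cycles. For example, $\kappa_{-1}(b)$ is a cycle character.

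Given cycle characters $\chi_i$ and elements $b_{ij}\in A^*(\cX)$, where $\chi_i$ and $b_{i0}$ have no term of degree zero, define a field theory $\Delta$ by
\begin{equation}\label{diag}
\Delta(e_i,\dots,e_i)=u_i\exp\Bigl(\chi_i+\sum_{j\ge0}\kappa_j(b_{ij})\Bigr),
\end{equation}
and by $\Delta=0$ when two colors are inserted.

(3) Let $I\cX$ be the inertia stack and $\iota$ its involution. Classes on $I\cX$ can be pulled back by evaluation at a marking or at a branch of a node \cite{AGV}. An \emph{$R$-matrix} is a series $R(z)\in\End(V)\otimes A^*(I\cX)[[z]]$, graded by $\deg z=1$, with degree zero part the identity, such that
\[
\bigl(R(z)\otimes\iota^*R(-z)\bigr)\eta^{-1}=\eta^{-1}.
\]
Define
\begin{equation}\label{graph}
(R\Delta)(v_1,\dots,v_n)=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\prod_{v}\Delta_v .
\end{equation}
Here $\Gamma$ runs over the dual graphs of prestable curves, $v$ over its vertices, and $\xi_{\Gamma*}$ is the Gysin map obtained by base change from the gluing morphism of coarse prestable curves. At the $l$-th leg we insert $R(\psi_l)v_l$, and at an edge with branches $h,h'$ we insert
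\[
\frac{\eta^{-1}-\bigl(R(\psi_h)\otimes R(\psi_{h'})\bigr)\eta^{-1}}{\psi_h+\psi_{h'}} .
\]
The classes $\psi$ are those of the coarse curve, and the coefficients of $R$ are pulled back by the corresponding evaluation maps.

\begin{theorem}\label{main}
Let $\Omega$ be a semisimple field theory over $\cX$, in cohomology or in Chow. There are a unique $R$-matrix, unique cycle characters $\chi_i$ and unique classes $b_{ij}$ as above such that
\[
\Omega=R\Delta .
\]
Conversely, any such data define a field theory with the same degree zero part.
\end{theorem}

\subsection{Consequences and limits}
For a large class of targets, including all rationally connected varieties, the cycle characters can be computed.

\begin{corollary}\label{rc}
Let $X$ be a smooth projective variety with $\CH_0(X)_{\mathbb Q}=\mathbb Q$. Every cycle character is of the form $\kappa_{-1}(b)$. Hence every semisimple field theory over $X$ is, on each connected component of $\cK_{g,n}(X)$, a combination of boundary classes decorated with $\psi$, $\kappa$ and evaluation classes.
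\end{corollary}

When $\cX$ is a point we recover Teleman's theorem without using the topology of mapping class groups. We also get its Chow version, asked for in \cite[\S1.4]{P}; see \ref{point}.

We do not compute the cycle characters of a general $X$. Our state space is the same on all twisted sectors, so theories whose monodromy permutes the $e_i$, as allowed in \cite{JKK}, are not covered. The example of fibrations is only a motivation, and we do not verify the axioms for it here.

\subsection{The method and its sources}
We work one degree at a time. A computation in genus $0$ and an argument with linear systems reduce the problem to \emph{additive} classes, which ignore markings and nodes. The main step shows that an additive class which vanishes on contracted curves is multiplied by $d$ under covers of degree $d$. To see this we write the cover as a spectral curve, and move its equation inside a vector bundle until it splits into linear factors. We then apply the result to flag bundles over auxiliary stacks, whose stabilizers are abelian. Thus twisted stable maps are needed even when $\cX$ is a point.

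The closest earlier result is that of Koll\'ar and Tian \cite{KT}, who compare deformation equivalence of stable maps with algebraic equivalence of their cycles; it concerns degree zero. The graph sum is Givental's, in the form of \cite{PPZ}, and graph sums over a target appear in \cite{JPPZ}. Lemma \ref{descent} is a variant of Kimura's descent \cite{Ki}. The class $h_j$ below comes from Mumford's formula \cite{Mu} for the Hodge bundle. Spectral curves and the passage to a flag bundle are classical devices. We identify admissible covers with twisted maps to $\cB G$ as in \cite{ACV}, and use the intersection theory of \cite{Vi}.

\section{Generalities on classes}

\subsection{Values at points}
The letter $K$ denotes a variable algebraically closed field of finite transcendence degree over $\mathbb C$. Put
\[
B^k(K)=\varinjlim A^k(T),
\]
the limit being over smooth projective varieties $T$ with a dominant morphism $\Spec K\to T$. Pullback along a surjection of smooth projective varieties is injective, so each $A^k(T)$ injects into $B^k(K)$. Any point $t\in T(K)$, dominant or not, gives a map $t^*\colon A^k(T)\to B^k(K)$, by resolving its closure.

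By the properness theorem of \cite{AV}, a twisted stable map over $K$ extends to a family over such a $T$, and two extensions agree after enlarging $T$. So a class of degree $k$ on $\cK_{g,n}(\cX)$ has a value in $B^k(K)$ at each $K$-point. It is determined by these values.

\begin{definition}
Let $U$ be a smooth, connected, separated Deligne--Mumford stack of finite type. Let $F$ assign an element of $B^k(K)$ to each isomorphism class in $U(K)$, for all $K$. We call $F$ \emph{algebraic} if there are a smooth projective variety $\overline W$, a class $\alpha\in A^k(\overline W)$, an open $W\subset\overline W$ and a proper surjection $p\colon W\to U$ such that $F(p(w))=w^*\alpha$ for all $w\in W(K)$.
\end{definition}

\begin{lemma}\label{descent}
If $F$ is algebraic, there is $\alpha_0\in A^k(U)$ such that $F(s(t))=t^*s^*\alpha_0$ for every morphism $s\colon T\to U$ from a smooth projective variety and every $t\in T(K)$.
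\end{lemma}

\begin{proof}
Let $h$ be an ample class on $\overline W$, let $e=\dim W-\dim U$, and write $p_*(h^e)=m[U]$, so $m>0$. Set $\alpha_0=p_*(\alpha h^e)/m$. Let $q_1,q_2$ be the projections of $W\times_UW$, and $\zeta$ the refined pullback of $[W\times W]$ along the diagonal of $U$. Then $p^*p_*\beta=q_{2*}(q_1^*\beta\cap\zeta)$ for every class $\beta$ on $W$.

The pullbacks $q_1^*\alpha$ and $q_2^*\alpha$ agree at the geometric generic point of any subvariety of $W\times_UW$, hence on a smooth projective model of it. Since $\zeta$ is algebraic, we get $p^*p_*(\alpha h^e)=\alpha\cdot p^*p_*(h^e)$, that is, $p^*\alpha_0=\alpha|_W$. Finally, $W\times_UT$ is proper and surjects onto $T$, so $s$ lifts to $W$ after an alteration of $T$.
\end{proof}

\begin{corollary}\label{homotopy}
Let $U$ be an open subset of a vector bundle over a smooth projective $T$, with complement of codimension $>k$. If $F$ is algebraic on $U$, then $F\circ s=F\circ s'$ for any two sections $s,s'\colon T\to U$.
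\end{corollary}

\begin{proof}
We have $A^k(U)=A^k(T)$.
\end{proof}

\subsection{The graph sum}\label{action}
We recall why $R\Delta$ satisfies the gluing axiom; the computation is that of \cite[\S2]{PPZ}, done on the smooth stack of prestable curves. Restrict \eqref{graph} to a family with a distinguished node. In the terms where this node is not an edge of $\Gamma$, the gluing axiom for $\Delta$ inserts $\eta^{-1}$ at the node. In the other terms the edge factor is multiplied by the excess class $-\psi_h-\psi_{h'}$. The sum is $(R(\psi_h)\otimes R(\psi_{h'}))\eta^{-1}$, as required. This proves the last sentence of Theorem \ref{main}.

\subsection{Cocycles}
Fix $\Omega^0$ and $k\ge1$. A \emph{cocycle} is a multilinear, equivariant system $\delta$ of classes of degree $k$ which satisfies the gluing axiom linearized at $\Omega^0$. This means that for a twisted stable map $C$ over $K$ with colored markings, whose normalization has components $C_v$,
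\begin{equation}\label{cocycle}
\delta(C)=\sum_{c}\ \prod_{\text{nodes }e}\theta_{c(e)}^{-1}\ \sum_v\delta(C_v)\prod_{w\ne v}\Omega^0(C_w),
\end{equation}
where $c$ runs over the colorings of the nodes. If two field theories with degree zero part $\Omega^0$ agree in degrees $<k$, their difference in degree $k$ is a cocycle.

There are two kinds of examples. First, let $\alpha$ be a system of classes which is additive under gluing, such as $\kappa_j(b)$ or a cycle character. We write $[\alpha]_i$ for the cocycle equal to $u_i\alpha$ when all colors are $i$, and to $0$ otherwise.

Second, let $r=\sum r_jz^j$, with $r_je_i=\sum_lr_j^{li}e_l$ and $r_j^{li}\in A^{k-j}(I\cX)$, satisfy
\begin{equation}\label{sympl}
\theta_l\,r_j^{li}=(-1)^{j+1}\theta_i\,\iota^*r_j^{il}.
\end{equation}
If $R$ is an $R$-matrix, so is $R\exp(r)$. This replacement leaves $R\Delta$ unchanged in degrees $<k$, and changes it in degree $k$ by a cocycle $\delta_r$ depending only on $r$. Suppose that the only nonzero entry of $r$ is $r_j^{ii}=a$, so $\iota^*a=(-1)^{j+1}a$. Then $\delta_r=[N_j(a)]_i$, where
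\begin{equation}\label{N}
N_j(a)=\sum_l\psi_l^j\ev_l^*a-\sum_{\Gamma\text{ with one edge}}\frac{1}{|\Aut\Gamma|}\,\xi_{\Gamma*}\frac{\psi_h^j\ev_h^*a+\psi_{h'}^j\ev_{h'}^*a}{\psi_h+\psi_{h'}} .
\end{equation}
Our task is to show that every cocycle is a sum of these examples.

\section{Genus zero}

For smooth $Z$ we have $A^k(\oM_{0,n}\times Z)=\bigoplus_jA^j(\oM_{0,n})\otimes A^{k-j}(Z)$, and an element of $A^j(\oM_{0,n})$ is determined by its integrals over the $j$-dimensional strata \cite{Ke}. For a system satisfying \eqref{cocycle}, only vertices of dimension $j$ contribute to such an integral. Hence the system is determined by its integrals over the spaces $\oM_{0,j+3}$, for $0\le j\le k$.

\subsection{Trivial curves}
Call a twisted map \emph{trivial} if it has genus $0$, degree $0$, and at most two twisted markings. Suppose that all markings except possibly the first two are untwisted. The components of the map are then determined by a point of $\oM_{0,n}\times I\cX$, the second coordinate being the evaluation at the first marking. By Lemma \ref{descent} a cocycle gives classes on $\oM_{0,n}\times I\cX$.

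On trivial curves $u_i=\theta_i$. Indeed, if $\lambda=u_i/\theta_i$ on a trivial curve with three markings, the degenerations of one with four markings give $\lambda^2=\lambda$.

For colors $i,l$ and a multiset $S$ of $j+1$ colors, let $c(i,l;S)\in A^{k-j}(I\cX)$ be the integral of $\delta$ over $\oM_{0,j+3}$, with the first two markings colored $i,l$ and the others colored by $S$. Let $c_0$ be its restriction to the untwisted sector $\cX$. This is symmetric in all $j+3$ colors.

\begin{proposition}\label{trivial}
\begin{enumerate}
\item If $c(i,l;l^{j+1})=0$ and $c_0(i^{j+3})=0$ for all $j$, all $i$ and all $l\ne i$, then $\delta$ vanishes on trivial curves.
\item Any cocycle satisfies these conditions after subtracting some $\delta_r$, with $r$ off-diagonal, and some cocycles $[\kappa_j(b)]_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Color the markings of $\oM_{0,j+4}$ by $i,l,a,b$ and a multiset $S$ of size $j$. Integrate $\delta$ over the pullbacks of the two points $(13|24)$ and $(12|34)$ of $\oM_{0,4}$. Only divisors with a three-pointed component contribute, and we get
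\[
1_{a=i}\,c(i,l;S+b)+1_{b=l}\,c(i,l;S+a)=1_{a=b}\,c(i,l;S+a)+1_{i=l}\,c_0(i,a,b,S).
\]
Take $a=i$. If $i\ne l$, this says:
\begin{equation}\label{two}
\begin{gathered}
c(i,l;S')=0\text{ unless }S'\text{ consists of }i\text{'s and }l\text{'s},\\
\text{and replacing one }l\text{ by }i\text{ in }S'\text{ changes the sign.}
\end{gathered}
\end{equation}
If $i=l$, it says that $c(i,i;S')$ is the pullback of $c_0(i,i,S')$. This proves (1).

For $\delta_r$ with $r$ off-diagonal, only the first leg contributes to $c(i,l;l^{j+1})$, and it gives $\theta_lr_j^{li}$. For any cocycle, \eqref{two} and the exchange of the first two markings give
$c(i,l;l^{j+1})=(-1)^{j+1}\iota^*c(l,i;i^{j+1})$, which is condition \eqref{sympl}. So these integrals can be removed. The cocycle $[\kappa_j(b)]_i$ does not affect them and has $c_0(i^{j+3})=\theta_ib$. This proves (2).
\end{proof}

\subsection{Abelian monodromy}
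Let $H$ be a finite abelian group, $M$ a $\Lambda$-vector space and $j\ge0$. Label the markings of $\oM_{0,n}$ by $a_1,\dots,a_n\in H$ with sum zero, and the branches of nodes so that the labels on each component have sum zero. For a function $\varphi\colon H\to M$ with $\varphi(-a)=(-1)^{j+1}\varphi(a)$, define $N_j(\varphi)\in A^j(\oM_{0,n})\otimes M$ by \eqref{N}, using the value of $\varphi$ on a label in place of an evaluation class.

Take $n=j+3$. Each marking, and each boundary divisor, splits the markings into two nonempty sets $J$ and $J^c$. Since $\int_{\oM_{0,m}}\psi_1^{m-3}=1$, the corresponding term of $N_j(\varphi)$ has integral
\begin{equation}\label{term}
(-1)^{|J|-1}\varphi(a_J),\qquad a_J=\sum_{l\in J}a_l .
\end{equation}
This expression is unchanged when $J$ is replaced by $J^c$. Thus
\begin{equation}\label{total}
\int_{\oM_{0,j+3}}N_j(\varphi)=\sum_{\emptyset\ne J\subset\{1,\dots,j+2\}}(-1)^{|J|-1}\varphi(a_J).
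\end{equation}

\begin{lemma}\label{abelian}
Suppose we are given classes in $A^j(\oM_{0,n})\otimes M$ for all $n$ and all labelings. Suppose they are equivariant under permutations, additive under gluing, and zero when all labels are $0$. Then they equal $N_j(\varphi)$ for a unique $\varphi$ as above with $\varphi(0)=0$.
\end{lemma}

\begin{proof}
Extend the system by zero to labelings with nonzero sum. It then satisfies \eqref{cocycle} in genus $0$ for the group algebra $\Lambda[H]$. The idempotents of this algebra are indexed by the characters $\rho$ of $H$, and $a=\sum\rho(a)e_\rho$. The proof of \eqref{two} used only genus $0$. It shows that the integral over $\oM_{0,j+3}$ is an $M$-linear combination of the functions $\prod_l\rho(a_l)$ and $\prod_l(\rho(a_l)-\rho'(a_l))$. For $\sum a_l=0$ it therefore has the form
\[
m_1+\sum_{\rho\ne1}m_\rho\prod_l\bigl(1-\rho(a_l)\bigr),
\]
and taking all $a_l=0$ gives $m_1=0$. By \eqref{total}, the function $\varphi=1-\rho+(-1)^{j+1}(1-\rho^{-1})$ has integral $\prod_l(1-\rho(a_l))$. This proves existence.

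If $\varphi(0)=0$ and \eqref{total} always vanishes, the linear extension of $\varphi$ to $\Lambda[H]$ kills a power of the augmentation ideal. That ideal is equal to its square, so $\varphi$ is constant, hence zero.
\end{proof}

\subsection{Double covers}\label{double}
Consider a family of admissible double covers $C'\to C$ with smooth general fiber, in which all branch points and all preimages of markings are marked. Then $\kappa_j(C')=2\kappa_j(C)$. The terms of \eqref{N} compare as follows.
\begin{itemize}
\item A marking or node of $C$ where the cover is \'etale contributes twice its term to $N_j(C')$.
\item A marking or node where the cover is ramified contributes $2^{-j}$ times its term, with the monodromy doubled.
\end{itemize}
Indeed, ramification divides each $\psi$ by $2$. At a node the term has degree $j-1$ in the $\psi$'s, and the smoothing parameter is replaced by its square root.

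For odd $j$ and $a\in A^{k-j}(\cX)$, pulled back to all of $I\cX$, put
\[
h_j(a)=\kappa_j(a)-N_j(a).
\]
For a constant function \eqref{total} gives $\int N_j(a)=a=\int\kappa_j(a)$. So $h_j(a)$ vanishes on trivial curves, by Proposition \ref{trivial}(1). On double covers of rational curves with a constant map to $\cX$, labeled by $H=\ZZ/2$, the comparison above gives
\begin{equation}\label{hyper}
h_j(a)(C')=N_j(\varphi),\qquad\varphi(0)=0,\quad\varphi(1)=(2-2^{-j})\,a .
\end{equation}

\section{Additive classes}

In this section $\cY$ is any proper Deligne--Mumford stack with projective coarse moduli space $Y$.

\subsection{Definitions}
A \emph{curve in $\cY$} over $K$ is a smooth projective curve $C$, possibly disconnected, with a morphism from its generic points to $\cY$. This extends uniquely to a representable morphism from a twisted curve with coarse space $C$, whose stacky points we call the \emph{twisted points}. Any cover of $C$ is again a curve in $\cY$.

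A connected curve is \emph{contracted} if it maps to a point of $Y_K$, and \emph{constant} if it factors through an object of $\cY(K)$. A contracted curve has \emph{abelian monodromy} if it factors through $\cB H\to\cY_K$ with $H$ finite abelian.

A \emph{family} will now be any twisted curve $\cC$ over a smooth projective $T$ with a morphism to $\cY$; it need not be connected, stable or representable. The coarse normalization $\cC_t^\nu$ of a geometric fiber is a curve in $\cY$.

\begin{definition}
An \emph{additive class} of degree $k$ on $\cY$ assigns to each isomorphism class of curves $C$ in $\cY$ an element $\gamma(C)\in B^k(K)$, compatibly with extension of $K$. We require that $\gamma$ be additive on disjoint unions, that it vanish on constant curves of genus $0$, and that $t\mapsto\gamma(\cC_t^\nu)$ be algebraic for every family.
\end{definition}

Additive classes pull back along morphisms of stacks. For a finite group $G$, a curve in $\cY\times\cB G$ is a curve $C$ in $\cY$ with a possibly ramified and disconnected $G$-cover $P$. A finite \'etale cover of a twisted curve is a twisted curve, so
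\begin{equation}\label{eps}
\gamma_G(C,P)=\gamma(P)-|G|\,\gamma(C)
\end{equation}
is an additive class on $\cY\times\cB G$.

\begin{lemma}\label{sections}
Let $\sC\to T$ be a projective family of nodal curves. Let $\cF$ be a coherent sheaf on $\sC$ which is locally free of positive rank on an open set dense in every fiber. If $L$ is a high power of an ample line bundle, a general section of $\cF\otimes L$ is generically nonzero on every component of every fiber.
\end{lemma}

\begin{proof}
Sections of $\cF\otimes L$ take arbitrary values at any $\dim T+1$ distinct points. So for each $t\in T$ the sections which fail on $\sC_t$ have codimension $>\dim T$.
\end{proof}

\subsection{Spectral covers}

\begin{theorem}\label{transfer}
Let $\gamma$ be an additive class on $\cY$ which vanishes on contracted curves. Then $\gamma(C')=d\,\gamma(C)$ for every cover $C'\to C$ of degree $d$ of a curve in $\cY$.
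\end{theorem}

\begin{proof}
We use induction on $d$. We may assume that both curves are connected and that $d\ge2$.

{\sc Step 1: the space of equations.}
The cover makes $C$ a curve in $\cY\times\cB\mathfrak S_d$. Add markings and extend it to a family of twisted stable maps over a smooth projective $T$. Let $\pi\colon\sC\to T$ be the coarse curve and $q\colon\sC'\to\sC$ the associated finite cover of degree $d$. The variety $\sC$ is normal, and $q$ is \'etale away from nodes and markings.

Let $L$ be a high power of an ample line bundle on $\sC$. View a point of the vector bundle $\bigoplus_{i=2}^d\pi_*L^i$ over $t$ as a polynomial
\[
Q=y^d+a_2y^{d-2}+\dots+a_d
\]
on $\sC_t$. Let $U$ be the open set where $Q\ne y^d$ on each component of $\sC_t$. Since $a_2$ can take arbitrary values at $k+1$ points, the complement of $U$ has codimension $>k$.

For $(t,Q)\in U(K)$, factor $Q=\prod Q_\mu^{m_\mu}$ over the function field of each component $E$ of $\sC_t$. Each irreducible factor defines a cover $\Sigma_\mu$ of $E^\nu$, hence a curve in $\cY$. Put
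\[
F(t,Q)=\sum_{E,\mu}m_\mu\,\gamma(\Sigma_\mu).
\]
Note that $m_\mu<d$, since $Q$ has no term $y^{d-1}$ and is not $y^d$.

{\sc Step 2: $F$ is algebraic.}
The generic polynomial is separable, and defines a curve in $\cY\times\sC$. Extend it to a family $\cC''$ of twisted stable maps over a smooth projective alteration $\overline W$ of a compactification of $U$. By Lemma \ref{descent}, the function $w\mapsto\gamma((\cC''_w)^\nu)$ is given by a class on $\overline W$. It suffices to show that it equals $F(t,Q)$ when $w\in\overline W(K)$ lies over $(t,Q)\in U(K)$.

Choose an arc $\Spec K[[\tau]]\to\overline W$ centered at $w$, whose generic point lies in the dense open set where $\cC''$ is the normalized spectral curve. Restrict everything to this arc. A component of $\cC''_w$ contracted in $\sC$ is contracted in $Y$, so it contributes $0$.

Fix a component $E$ of $\sC_t$, with discrete valuation ring $\cO_E$. The coarse space of $\cC''$ is a normal surface with reduced special fiber, finite over the generic point of $E$. Its ring of functions over $\cO_E$ is a free algebra $B$ of rank $d$, and $B/\tau B=\prod K(E')$, where $E'$ runs over the components dominating $E$. Trivialize $L$ over $\cO_E$. Then $y\in B$, with characteristic polynomial the given one. Reducing modulo $\tau$ shows that each $E'$ covers some $\Sigma_\mu$, and that the degrees of those covering $\Sigma_\mu$ add up to $m_\mu$.

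As $\cY$ is separated, the generic map from $E'$ to $\cY$ is the one pulled back from $E$. Since $m_\mu<d$, the inductive hypothesis shows that these components contribute $m_\mu\gamma(\Sigma_\mu)$.

{\sc Step 3: two sections.}
Let $\cF\subset q_*\cO_{\sC'}$ be the kernel of the trace, and $y$ a general section of $\cF\otimes L$. By Lemma \ref{sections} its characteristic polynomial is a section $T\to U$. As $y$ separates the points of a general fiber of $q$, the generic value of $F$ on this section is $\gamma(C')$.

Next take a general section $s$ of $L$ and distinct constants $c_1,\dots,c_d$ with sum zero. Then $\prod(y-c_is)$ is a section $T\to U$ on which the generic value of $F$ is $d\,\gamma(C)$. Corollary \ref{homotopy} finishes the proof.
\end{proof}

\begin{corollary}\label{flag}
Suppose that $\cY$ is the quotient of an algebraic space by some $\mathrm{GL}_N$, and that $\gamma$ vanishes on contracted curves with abelian monodromy. Then the conclusion of Theorem \ref{transfer} holds, and $\gamma(C)$ is a linear function of the cycle of $C$ in $Y_K$.
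\end{corollary}

\begin{proof}
Let $\cY'\to\cY$ be the bundle of complete flags in the standard vector bundle. It has projective coarse space, and its stabilizers are finite subgroups of a Borel subgroup, hence abelian. So the theorem applies on $\cY'$. Every curve in $\cY$ lifts to $\cY'$, which gives the first claim.

A contracted curve has a constant cover, which in turn covers a constant $\PP^1$. So $\gamma$ vanishes on it. Two connected curves with the same one-dimensional image have a common cover on which their maps to $\cY$ are isomorphic. This gives the second claim.
\end{proof}

\subsection{Abelian covers}

\begin{proposition}\label{kummer}
Let $Z$ be a smooth projective variety, $H$ a finite abelian group, and $\gamma$ an additive class on $Z\times\cB H$ which vanishes on contracted curves of genus $0$. Then $\gamma(C,P)$ does not depend on the $H$-cover $P$.
\end{proposition}

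\begin{proof}
Write $H=H'\times\mu_m$. It is enough to show that $\gamma$ is unchanged when the $\mu_m$-component of $P$ is made trivial. Extend $(C,P)$ to a family as before, with coarse curve $\sC$ and $\mu_m$-cover $q\colon\sC'\to\sC$. Let $U\subset\pi_*L^m$ consist of the pairs $(t,s)$ with $s$ nonzero on each component of $\sC_t$; its complement has codimension $>k$. Let $F(t,s)$ be the value of $\gamma$ on $\sC_t^\nu$, with its given map to $Z\times\cB H'$ and with the $\mu_m$-cover $y^m=s$.

Extend the generic curve to a family of twisted stable maps into $Z\times\cB H\times\sC$, and argue along arcs as in Step 2 above. This time the map to $\sC_t$ has degree one. So each component of a limit is either rational and contracted, or maps birationally to a component of $\sC_t$ and carries the cover $y^m=s$. Hence $F$ is algebraic.

Let $y$ be a general section of $\cF\otimes L$, where $\cF\subset q_*\cO_{\sC'}$ is the eigensheaf of the standard character, and let $\sigma$ be a general section of $L$. By Lemma \ref{sections}, $y^m$ and $\sigma^m$ are sections of $U$. They give the original cover and the trivial one, and Corollary \ref{homotopy} applies.
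\end{proof}

\section{Removing the markings}

\subsection{The statement}

\begin{proposition}\label{marks}
Let $\delta$ be a cocycle which vanishes on trivial curves. Then $\delta$ vanishes whenever two markings have different colors. Moreover, there are additive classes $\gamma_i$ on $\cX$ such that $\delta(C)=u_i(C)\gamma_i(C^\nu)$ when all markings have color $i$.
\end{proposition}

Let $C$ be a connected curve in $\cX$. It may be marked by any nonempty finite set which contains the twisted points and makes the map stable. Letting two markings collide shows that $u_i(C)$ does not depend on this set. We will prove:
\begin{itemize}
\item[$(*)$] $\delta(C)=0$ if two colors occur, and for a single color $\delta(C)$ does not depend on the set of markings.
\end{itemize}
This suffices. Put $\gamma_i=\delta/u_i$; then \eqref{cocycle} gives the stated formulas for nodal curves. After an alteration of the base, any family differs from a union of families of marked twisted stable maps only by trivial components: add markings and stabilize as in \cite[\S9]{AV}. So $\gamma_i$ is additive.

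\subsection{Proof of $(*)$}
We use induction on the triple (genus, degree, number of twisted points), ordered lexicographically. For trivial curves there is nothing to prove, so let $C$ be nontrivial. Fix colored markings $x_1,\dots,x_n$ and a color $i$.

Marking only the twisted points makes $C$ stable, unless $C$ is contracted of genus one without twisted points, in which case we mark $x_1$. Extend this map to a stable family $\cC\to T$, and let $T^\circ$ be the locus of smooth fibers. We may assume that all the $x_l$ extend to sections of the coarse curve, which are allowed to collide.

For $t\notin T^\circ$, every component of $\cC_t^\nu$ precedes $C$ in our order. Indeed, if one has the same genus and degree as $C$, then each rational tree attached to it carries at least two of the twisted markings.

{\sc Step 1: a function of divisors.}
Let $t$ be a geometric point of $T^\circ$ and $D\ne0$ an effective divisor on the coarse fiber. Mark $\cC_t$ at the points $x_l(t)$ and at the support of $D$, giving the latter the color $i$. Let $F(t,D)$ be the resulting value of $\delta$, or $0$ if some point receives two colors. For $t\notin T^\circ$, let $F(t)$ be $u_i\gamma_i(\cC_t^\nu)$ if all $x_l$ have color $i$, and $0$ otherwise.

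When a general fiber, marked at the $x_l$ and at a reduced divisor, specializes over $t$, its stable limit is $\cC_t$ with some trivial components inserted. By \eqref{cocycle} and induction, the value of $\delta$ on the limit is $F(t)$ if $t\notin T^\circ$. If $t\in T^\circ$ it is $F(t,D)$, where $D$ is the limit of the divisor.

{\sc Step 2: linear systems.}
Let $L$ be a line bundle on $C$ of degree $>2g+k$. We claim that $F$ is constant on $|L|$. After enlarging $T$, we may assume that $L$ extends over $T^\circ$, and that $\pi_*L$ and $\pi_*L^3$ extend to vector bundles on $T$. Let $\PP$ and $\PP'$ be their bundles of lines.

By Step 1, $F$ is algebraic on $\PP'$. So it is given by a class $\sum_{j=0}^k\alpha_j\zeta^j$, where $\alpha_j\in A^{k-j}(T)$ and $\zeta$ is the hyperplane class. Suppose that a smooth projective $S$ maps to $T\setminus T^\circ$. Then $F$ is constant along the fibers of $\PP'_S\to S$, so the class descends to $S$. Hence $\alpha_j|_S=0$ for $j\ge1$.

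Consider the rational maps $\PP\times_T\PP\dashrightarrow\PP'$ given by $(s,s')\mapsto s^2s'$ and $(s,s')\mapsto ss'^2$. They are morphisms over $T^\circ$. On a common resolution, $\zeta$ pulls back to $2\zeta_1+\zeta_2$ and to $\zeta_1+2\zeta_2$, up to divisors lying over $T\setminus T^\circ$. These divisors are annihilated by $\alpha_j$ for $j\ge1$. Since $F$ depends only on the support of $D$, the two pullbacks of our class agree. Thus
\[
\sum_j\alpha_j(2\zeta_1+\zeta_2)^j=\sum_j\alpha_j(\zeta_1+2\zeta_2)^j\qquad\text{on }\PP\times_T\PP .
\]
The rank of $\pi_*L$ exceeds $k$, so we may compare coefficients of $\zeta_1^j$. This gives $(2^j-1)\alpha_j=0$. Hence $F$ is constant on $|L^3|$, and $F(D)=F(3D)$ is constant on $|L|$.

{\sc Step 3: conclusion.}
Let $D,D'$ be nonzero effective divisors on $C$. Replacing them by multiples, assume that their degrees are large. Choose $m$ and an effective $D''$ with $mD\sim D'+D''$. Then
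\[
F(D)=F(mD)=F(D'+D'')=F(2D'+D'')=F(mD+D')=F(D+D').
\]
By symmetry $F(D)=F(D')$.

Now let $i$ be the color of $x_1$, so that $\delta(C)=F(x_1)$. If some $x_l$ has another color, then $\delta(C)=F(x_l)=0$. Otherwise $F(x_1)=F(D)$ shows that adding markings does not change $\delta$. This proves $(*)$. \qed

\section{Proof of the main theorem}

\subsection{Classification of cocycles}

\begin{proposition}\label{linear}
Every cocycle of degree $k$ can be written uniquely as
\[
\delta_r+\sum_i\Bigl[\chi_i+\sum_{j=0}^k\kappa_j(b_{ij})\Bigr]_i,
\]
with $r$ as in \eqref{sympl}, $b_{ij}\in A^{k-j}(\cX)$, and $\chi_i$ a cycle character of degree $k$.
\end{proposition}

\begin{proof}
By Propositions \ref{trivial} and \ref{marks}, for existence we may assume that the cocycle is $[\gamma]_i$, with $\gamma$ an additive class on $\cX$.

We use the following construction several times. Let $Z$ be smooth and proper, $H$ finite abelian, and $\epsilon$ an additive class on $Z\times\cB H$. Consider curves of genus $0$ with a constant map to $Z$ and with monodromies $a_1,\dots,a_n\in H$. Their components are determined by a point of $\oM_{0,n}\times Z$. By Lemmas \ref{descent} and \ref{abelian}, on such curves $\epsilon=\sum_jN_j(\varphi_j)$ for unique functions $\varphi_j\colon H\to A^{k-j}(Z)$ with $\varphi_j(0)=0$. We call these the \emph{local functions} of $\epsilon$. By uniqueness they are compatible with morphisms $Z'\to Z$ and homomorphisms $H'\to H$.

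{\sc Step 1: double covers.}
Consider the local functions of the class $\gamma_{\ZZ/2}$ of \eqref{eps}, with $Z=\cX$. They vanish for even $j$, by parity. For odd $j$, formula \eqref{hyper} lets us make them vanish by subtracting a class $h_j(a)$ from $\gamma$. We do so.

Choose a surjection $Z\to\cX$ from a smooth projective variety. In Steps 1--3 we pull $\gamma$ back to $Z$. By Proposition \ref{kummer}, $\gamma_{\ZZ/2}=0$ on $Z\times\cB(\ZZ/2)$.

{\sc Step 2: abelian covers.}
Let $H$ be abelian, and let $\varphi_j$ be the local functions of $\gamma_H$. Fix $j$. Take an $H$-cover $P$ of $\PP^1$ with monodromies $a_1,\dots,a_{j+3}$, constant in $Z$. Let $q\colon\PP^1\to\PP^1$ be the double cover branched at the first two markings. Then $q^*P$ is a double cover of $P$, so Step 1 gives
\[
\gamma_H(\PP^1,q^*P)-2\gamma_H(\PP^1,P)=0.
\]
This is an identity on the product of $Z$ with a finite cover of $\oM_{0,j+3}$, and we push it forward to $Z$. By \ref{double}, the only surviving terms come from the first two markings and the nodes separating them, with $\varphi_j$ replaced by
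\[
\widetilde\varphi(a)=2^{-j}\varphi_j(2a)-2\varphi_j(a).
\]
By \eqref{term} we obtain
\[
\sum_{I\subset\{3,\dots,j+3\}}(-1)^{|I|}\,\widetilde\varphi(a_1+a_I)=0
\]
for arbitrary $a_1,a_3,\dots,a_{j+3}$. So $\widetilde\varphi$ kills a power of the augmentation ideal, and $\widetilde\varphi=0$ as in Lemma \ref{abelian}. Thus $\varphi_j(2a)=2^{j+1}\varphi_j(a)$. Since $\varphi_j$ takes finitely many values, it vanishes. By Proposition \ref{kummer}, $\gamma_H=0$ on $Z\times\cB H$.

{\sc Step 3: constant curves.}
Let $G$ be any finite group. If a $G$-cover is induced from an $H$-cover with $H\subset G$ abelian, then $\gamma_G=[G:H]\gamma_H=0$ on it. So Corollary \ref{flag} applies to $\gamma_G$ on $Z\times\cB G$. A $G$-cover $P\to C$ becomes trivial when pulled back to $P$. Hence $|G|\gamma_G(C,P)=0$, that is, $\gamma(P)=|G|\gamma(C)$ for all curves in $Z$.

A constant curve $C$ in $\cX$ lifts to $Z$. Choose a finite map $C\to\PP^1$. Its Galois closure is Galois over both $C$ and $\PP^1$, so $\gamma(C)=0$.

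{\sc Step 4: twisted sectors.}
A component $\mathcal Z$ of $I\cX$ which parametrizes automorphisms of order $m$ comes with a morphism $\mathcal Z\times\cB(\ZZ/m)\to\cX$. Let $\varphi_j$ be the local functions of the pullback of $\gamma$. The elements $\varphi_j(1)$, for all $\mathcal Z$, define $a'_j\in A^{k-j}(I\cX)$. For any morphism $Z\times\cB H\to\cX$, an element $h\in H$ gives a map $Z\to I\cX$. By compatibility, the $j$-th local function of the pullback of $\gamma$ sends $h$ to the pullback of $a'_j$. In particular $\iota^*a'_j=(-1)^{j+1}a'_j$, and $a'_j$ vanishes on the untwisted sector.

The class $N_j(a'_j)$ vanishes on constant curves, and so on trivial curves by Proposition \ref{trivial}(1). It is therefore an additive class. Subtract $\sum_jN_j(a'_j)$ from $\gamma$. Now $\gamma$ vanishes on constant curves, and all the local functions just considered are zero.

A morphism $\cB H\to\cX_K$ spreads out to $Z\times\cB H\to\cX$ with $Z$ smooth and projective. So Proposition \ref{kummer} shows that $\gamma$ vanishes on all contracted curves with abelian monodromy. A smooth separated Deligne--Mumford stack over $\mathbb C$ with quasi-projective coarse space is a quotient stack \cite[Theorem 4.4]{Kr}. By Corollary \ref{flag}, $\gamma$ is a cycle character. This proves existence.

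{\sc Step 5: uniqueness.}
Suppose that the displayed sum is zero. Cycle characters vanish on contracted curves. The integrals $c(i,l;l^{j+1})$ show that $r$ is diagonal. Let $a_{ij}$ be the restriction of $r_j^{ii}$ to the untwisted sector; it vanishes for even $j$ by \eqref{sympl}. The integrals $c_0(i^{j+3})$ give $b_{ij}=-a_{ij}$. Writing $r_j^{ii}=a_{ij}+a'_{ij}$, we have
\[
\chi_i-\sum_jh_j(a_{ij})+\sum_jN_j(a'_{ij})=0 .
\]
On constant hyperelliptic curves, \eqref{hyper} and Lemma \ref{abelian} give $a_{ij}=0$. The local functions of Step 4 then give $a'_{ij}=0$, and finally $\chi_i=0$.
\end{proof}

\subsection{End of the proof}
Start with $R=1$ and $\Delta=\Omega^0$. Suppose that $\Omega$ and $R\Delta$ agree in degrees $<k$. By \ref{action} both are field theories, so their difference in degree $k$ is a cocycle. Decompose it by Proposition \ref{linear}. Multiply $R$ by $\exp(r)$, and add the remaining terms to the exponents in \eqref{diag}. The two theories now agree in degrees $\le k$. This step changes the data only in degrees $\ge k$, so the process converges.

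If two sets of data give the same theory, their difference in the lowest degree where they differ contradicts the uniqueness in Proposition \ref{linear}. Theorem \ref{main} is proved. \qed

\section{Some special targets}

\subsection{Targets with trivial zero-cycles}
We prove Corollary \ref{rc}. Let $n=\dim X$, and let $\chi$ be a cycle character of degree $k$. It defines a linear function on the $1$-cycles of $X_K$. Let $U$ be smooth, and consider a cycle on $U\times X$ whose components are equidimensional of relative dimension one over $U$. By stable reduction of the generic fibers, the value of $\chi$ on its specializations is an algebraic function on $U$. So for $U=T$ projective we get an element of $A^k(T)$. By Corollary \ref{homotopy}, this element is invariant under homotopies given by such cycles over $T\times\mathbb A^1$.

We now use Friedlander--Voevodsky duality \cite[Theorem 7.1]{FV}. For smooth projective $T$ and $S$, it identifies $\CH_{\dim T+e}(T\times S)$ with the group of cycles equidimensional of relative dimension $e$ over $T$, modulo these homotopies. With $S=X$ and $e=1$ we obtain homomorphisms
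\[
\chi\colon\CH^{n-1}(T\times X)\to A^k(T),
\]
compatible with pullback in $T$.

Since $\CH_0(X)_{\mathbb Q}=\mathbb Q$, the theorem of Bloch and Srinivas \cite{BS} writes the diagonal of $X$, with rational coefficients, as $[X\times x]+(\sigma\times1)_*\Gamma$. Here $\sigma\colon S\to X$ is a morphism from a smooth projective scheme of pure dimension $n-1$, and $\Gamma\in\CH^{n-1}(S\times X)_{\mathbb Q}$. Compose with the correspondence $[\cC]$ of a family over $T$. The first term gives zero for dimension reasons, so
\[
[\cC]=\Gamma\circ(1\times\sigma)^*[\cC].
\]
By duality with $e=0$, after an alteration of $T$ the class $(1\times\sigma)^*[\cC]$ is a combination, with coefficients $m_l$, of graphs of morphisms $s_l\colon T\to S$. Therefore
\[
\chi(\cC)=\sum_lm_l\,s_l^*\chi(\Gamma)=\pi_*f^*\bigl(\sigma_*\chi(\Gamma)\bigr).
\]
So $\chi=\kappa_{-1}(b)$ with $b=\sigma_*\chi(\Gamma)$. \qed

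\subsection{The point}\label{point}
When $\cX$ is a point all cycle characters vanish. Suppose that $\Omega$ also satisfies the unit axiom, and write $\Omega=R\Delta$. The unit-preserving action of $R$ on $\Omega^0$ gives a theory with unit \cite[\S2]{PPZ}, of the form $R\Delta'$. If $\Delta\ne\Delta'$, the difference of the two theories in lowest degree $k$ is $\sum_i[\kappa_k(b_i)]_i$, with some $b_i\ne0$. This violates the unit axiom, since $\kappa_k$ is zero on $\oM_{0,k+2}$ and nonzero on $\oM_{0,k+3}$. The classes without markings are determined by their pullbacks to $\oM_{g,1}$.

This is Teleman's theorem, now in the Chow ring as well. By uniqueness, a theory in Chow has the same $R$-matrix as its image in cohomology. For example, the formula of \cite{MOPPZ} for the Chern character of the Verlinde bundles holds modulo rational equivalence.

\begin{thebibliography}{MOPPZ}

\bibitem[ACV]{ACV} D. Abramovich, A. Corti and A. Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra 31 (2003).

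\bibitem[AGV]{AGV} D. Abramovich, T. Graber and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem[AV]{AV} D. Abramovich and A. Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[BS]{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[CG]{CG} T. Coates and A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem[CM]{CM} R. Cohen and I. Madsen, \emph{Surfaces in a background space and the homology of mapping class groups}, Proc. Sympos. Pure Math. 80 (2009).

\bibitem[FV]{FV} E. Friedlander and V. Voevodsky, \emph{Bivariant cycle cohomology}, in Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143 (2000).

\bibitem[Gi]{Gi} A. Givental, \emph{Semisimple Frobenius structures at higher genus}, Internat. Math. Res. Notices (2001).

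\bibitem[Gr]{Gr} P. Griffiths, \emph{On the periods of certain rational integrals II}, Ann. of Math. 90 (1969).

\bibitem[JKK]{JKK} T. Jarvis, R. Kaufmann and T. Kimura, \emph{Pointed admissible $G$-covers and $G$-equivariant cohomological field theories}, Compos. Math. 141 (2005).

\bibitem[JPPZ]{JPPZ} F. Janda, R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Double ramification cycles with target varieties}, J. Topol. 13 (2020).

\bibitem[Ke]{Ke} S. Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).

\bibitem[Ki]{Ki} S. Kimura, \emph{Fractional intersection and bivariant theory}, Comm. Algebra 20 (1992).

\bibitem[KT]{KT} J. Koll\'ar and Z. Tian, \emph{Stable maps of curves and algebraic equivalence of 1-cycles}, arXiv:2302.07069.

\bibitem[Kr]{Kr} A. Kresch, \emph{On the geometry of Deligne--Mumford stacks}, Proc. Sympos. Pure Math. 80 (2009).

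\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[MOPPZ]{MOPPZ} A. Marian, D. Oprea, R. Pandharipande, A. Pixton and D. Zvonkine, \emph{The Chern character of the Verlinde bundle over $\oM_{g,n}$}, J. Reine Angew. Math. 732 (2017).

\bibitem[Mu]{Mu} D. Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and geometry II, Birkh\"auser (1983).

\bibitem[P]{P} R. Pandharipande, \emph{Cohomological field theory calculations}, Proc. ICM 2018; arXiv:1712.02528.

\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Relations on $\oM_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Te]{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[Ts]{Ts} H.-H. Tseng, \emph{Orbifold quantum Riemann--Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).

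\bibitem[Vi]{Vi} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).

\end{thebibliography}
\end{document}
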